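# Undecidable finiteness properties of soluble linear groups over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that no algorithm decides whether a finitely generated subgroup of a suitable fixed $S$-arithmetic Borel group over a global function field is finitely presented. For soluble matrix groups over $\mathbb F_q(x,y)$, the step from type $F_{j-1}$ to type $F_j$ is undecidable whenever $2\le j<q$. For every $m$, the same construction gives a soluble group of type $F_m$ with unsolvable word problem. It also gives soluble linear groups of type $F_m$ whose Dehn functions exceed any given recursive function.

---

A group is *of type $F_m$* if it has a classifying space with finite $m$-skeleton. It is *of type $FP_m$* if the trivial module $\mathbb Z$ has a projective resolution whose terms up to degree $m$ are finitely generated. Type $F_1$ means finitely generated, type $F_2$ means finitely presented, and $F_m$ implies $FP_m$.

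For soluble groups one hopes to read these properties off a finite amount of linear or convex data. This has been achieved for several classes.

- **Metabelian groups.** Bieri and Strebel [7] characterized finite presentability by a condition on valuations. Bieri and Groves [6] conjectured the corresponding criterion for type $FP_m$; see [4, 9, 16] for proofs in special cases.
- **Number fields.** Abels [2] characterized the finitely presented soluble $S$-arithmetic groups by the weights on the first two homology groups of a nilpotent Lie algebra. Higher finiteness properties of important examples are determined in [3, 23].
- **Function fields.** Bux [10] proved that the $S$-arithmetic Borel subgroups of Chevalley groups are of type $F_{|S|-1}$ and not of type $FP_{|S|}$. He also estimated the finiteness properties of their normal subgroups with abelian quotient. Santos Rego [21] treats further group schemes and more general rings.
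- **Type $FP_\infty$.** By Kropholler's theorem [17], a soluble group of type $FP_\infty$ is virtually torsion-free of finite rank and linear over $\mathbb Q$.

On the other hand, Kharlampovich [14] constructed a finitely presented soluble group with unsolvable word problem. Kharlampovich, Myasnikov and Sapir [15] constructed finitely presented residually finite soluble groups with arbitrarily large recursive Dehn functions.

The list above suggests that such behaviour might disappear for linear groups, or for groups of type $F_m$ with $m$ large. We show that it does not. Throughout the paper, $m\ge2$ is an integer and $q>m$ is a power of a prime $p$.

**Theorem A.**

1. *Let $K$ be a global function field containing $\mathbb F_q$. There are an integer $n$ and a finite set $S'$ of places with the following property. If $\mathcal B\le \mathrm{SL}_n$ is the group of upper triangular matrices, no algorithm decides whether a given finite subset of $\mathcal B(\mathcal O_{S'})$ generates a finitely presented group. This remains true if the group is promised to be either of type $F_m$ or not of type $FP_2$.*
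2. *Let $2\le j\le m$. Consider finite sets of matrices over $\mathbb F_q(x,y)$ that generate a soluble group which is either of type $F_m$, or of type $F_{j-1}$ but not $FP_j$. No algorithm decides which alternative holds.*

Thus the known criteria have no effective extension to all soluble linear groups, even inside the groups studied in [10].

**Theorem B.** *There is a soluble group of derived length $3$ and type $F_m$ whose word problem is unsolvable.*

We know of no earlier example for $m\ge3$. The result is optimal in two respects, because the word problem is solvable in finitely generated metabelian groups and in soluble groups of type $F_\infty$.

**Theorem C.** *For every recursive function $g$, there is a soluble group of type $F_m$ that is linear over $\mathbb F_q(x,y)$ and whose Dehn function satisfies $\delta(r)\ge g(r)$ for all large $r$.*

Gersten asked whether the Dehn functions of finitely presented linear groups have a uniform upper bound; see the introduction of [15]. Theorem C shows that there is no recursive one. Our examples have positive characteristic, and we make no claim about linear groups in characteristic zero.

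The main tool is Theorem 3.2. It attaches a soluble linear group to a simplicial complex with a coefficient system. As in the work of Bestvina and Brady [5], the finiteness properties of the group reflect the homology of the complex. The coefficient ring may act differently at different vertices, and this freedom lets the boundary map carry out a computation.

Several ingredients are borrowed. Horospheres in products of trees are used as in [4, 9, 10]. The groups of Section 2 are relatives of Abels's groups [1, 3]. Running counter machines inside a soluble group is Kharlampovich's idea, and the use of machines that always halt to obtain large Dehn functions comes from [15].

Sections 1 and 2 contain the topology, and Section 3 contains the construction. The machines are introduced in Section 4. Theorems B and A(2) are proved in Section 5, Theorem C in Section 6, and Theorem A(1) in Section 7.

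## 1 Preliminaries on coset complexes and resolutions

Put $k=\mathbb F_q$. Unmarked tensor products are taken over $k$.

**Citation 1.1** ([8]; see [10, Corollary 3.3 and Proposition 4.1]). *A group that acts cellularly, cocompactly and with finite cell stabilizers on an $(m-1)$-connected complex is of type $F_m$. Retracts of groups of type $F_m$ are of type $F_m$.*

A *cell complex* will be a regular CW-complex whose closed cells are convex polytopes. A map of cell complexes is a *projection* if every closed cell has the form $\sigma\times\tau$ and is mapped onto a closed cell $\tau$ by forgetting the first factor.

**Lemma 1.2.** *Let $f\colon Z\to Y$ be a projection all of whose point preimages are $(m-1)$-connected. Then $Z$ is $(m-1)$-connected if and only if $Y$ is.*

*Proof.* We apply Quillen's fibre theorem [20, Proposition 7.6] to the face posets. It gives the conclusion provided that, for each cell $\tau$ of $Y$, the poset of closed cells $e$ with $f(e)\supseteq\tau$ is $(m-1)$-connected. The order-preserving map $e\mapsto e\cap f^{-1}(\tau)$ deformation retracts this poset onto the poset of cells with image $\tau$. The latter is the face poset of the preimage of an interior point of $\tau$. ∎

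Let $X$ be a cell complex and $V$ an abelian group. Suppose that subgroups $V_x\le V$, for $x\in X$, are constant along open cells and can only grow on passing to a face. The *coset complex* is
$$X\langle V\rangle=(X\times V)/\!\sim,\qquad (x,u)\sim(x,u')\iff u-u'\in V_x .$$
It has one cell for each pair consisting of a cell $\sigma$ of $X$ and a coset of $V_\sigma$.

**Definition 1.3.** Let $\Lambda$ be a group. A $k\Lambda$-module $V$ is *regular* if there are

- a cell complex $X$ on which $\Lambda$ acts cocompactly with finite cell stabilizers, and
- a family of finite subspaces $V_x$ as above, with $gV_x=V_{gx}$,

such that $X\langle V\otimes F\rangle$ is $(m-1)$-connected for every $k$-vector space $F$. Here the subgroups used are $V_x\otimes F$.

It suffices to check finite-dimensional $F$, since the general case is a directed union of these.

**Observation 1.4.** If $V$ is regular, then so is $V\oplus k$, where $k$ is the trivial module: the subspaces $V_x\oplus k$ give the same coset complexes. Moreover, $V^c\rtimes\Lambda$ acts cocompactly with finite stabilizers on $X\langle V\otimes k^c\rangle$. By Citation 1.1, the group $C\rtimes\Lambda$ is therefore of type $F_m$ for every direct summand $C$ of $V^c$.

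The space $F$ appears in the definition for the sake of the next lemma.

**Lemma 1.5.** *If $V$ is a regular $\Lambda$-module and $V'$ is a regular $\Lambda'$-module, then $V\otimes V'$ is a regular $(\Lambda\times\Lambda')$-module.*

*Proof.* Use $X\times X'$ and the subspaces $V_x\otimes V'_{x'}$. There is a projection
$$(X\times X')\langle V\otimes V'\otimes F\rangle\longrightarrow X'\langle V'\otimes(V\otimes F)\rangle .$$
Its target is $(m-1)$-connected because $V'$ is regular. A point of the target consists of a point $x'$ and a coset of $V\otimes V'_{x'}\otimes F$. Its preimage is a copy of $X\langle V\otimes(V'_{x'}\otimes F)\rangle$, which is $(m-1)$-connected because $V$ is regular. Lemma 1.2 applies. ∎

**Lemma 1.6.** *Let $C$ be a non-negative chain complex of $\Lambda$-modules. Suppose that $C'\rtimes\Lambda$ is of type $F_m$ whenever $C'$ is a finite direct sum of terms of $C$, repetitions allowed. Then there is a connected CW-complex $Y$ with finite $m$-skeleton such that*
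$$\pi_1(Y)=H_0(C)\rtimes\Lambda,\qquad \pi_{n+1}(Y)=H_n(C)\quad(n\ge1),$$
*where $\pi_1(Y)$ acts on the higher homotopy groups through $\Lambda$.*

*Proof.* The Dold–Kan correspondence [13, Chapter III] gives a simplicial $\Lambda$-module $D$ with $\pi_nD=H_n(C)$. Each $D_j$ is a finite direct sum of terms of $C$. The classifying space of the simplicial group $D\rtimes\Lambda$ has the stated homotopy groups.

This classifying space is the realization of the simplicial space $j\mapsto B_j=B(D_j\rtimes\Lambda)$. It is homotopy equivalent to the realization formed without degeneracies [22, Appendix A]. So it is built by successively attaching $B_j\times\Delta^j$ along $B_j\times\partial\Delta^j$.

At each stage, replace $B_j$ by a homotopy equivalent complex with finite $m$-skeleton, and make the attaching map cellular. Stage $j$ then adds finitely many cells of dimension at most $m$, and none of them if $j>m$. ∎

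## 2 Polynomials over products of trees

We fix the following notation.

- $S=k^\times\cup\{\infty\}$ is a set of $q$ rational places of $k(t)$.
- $R=\mathcal O_S=k[t,(t^{q-1}-1)^{-1}]$. By partial fractions, $R$ is additively generated by its units.
- $\mathrm{Aff}(R)=R\rtimes R^\times$ is the affine group. It is metabelian, and it is generated by the translation by $1$ together with the multiplications by $c$ and $t-c$ for $c\in k^\times$.
- $K_v$, $\mathcal O_v$ and $\pi_v$ are the completion, its valuation ring and a uniformizer at $v\in S$.
- $T_v$ is the tree whose vertices are the discs $a+\pi_v^{-h}\mathcal O_v$. Each disc is joined to its maximal proper subdiscs. The integer $h$ extends affinely to a height function $h_v\colon T_v\to\mathbb R$.
- For $x\in T_v$, the disc $D(x)$ is $x$ itself if $x$ is a vertex. Otherwise it is the larger endpoint of the edge containing $x$.
- $P_n(E)$ is the space of polynomials in $z_1,\dots,z_n$ with coefficients in a module $E$ and of degree at most one in each variable.

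We first work at a single place. Let $E$ be a $K_v$-vector space, and let $L$ be an $\mathcal O_v$-submodule that spans $E$. For $x\in T_v^n$ put
$$P_n(E)_x=\{f\in P_n(E): f(D(x_1)\times\dots\times D(x_n))\subseteq L\}.$$
Let $Y_n(E,L)=T_v^n\langle P_n(E)\rangle$ be the resulting coset complex.

**Lemma 2.1.** *The complex $Y_n(E,L)$ is $(n-1)$-connected.*

*Proof.* For $n=0$ the claim is that $E/L$ is non-empty. Let $n\ge1$, and project $Y=Y_n(E,L)$ to the last tree. The fibre over a disc $D$ is
$$Y_D=Y_{n-1}\bigl(P_1(E),\{g:g(D)\subseteq L\}\bigr),$$
which is $(n-2)$-connected by induction.

For $D'\subseteq D$ there is a natural quotient map $r_{D'}\colon Y_D\to Y_{D'}$. The part of $Y$ over an edge is the mapping cylinder of such a map. Hence $Y$ is a tree of $(n-2)$-connected spaces, and each $r_{D'}$ is homotopic in $Y$ to the inclusion of $Y_D$.

The zero polynomial defines a contractible subcomplex $T_v^n\subseteq Y$. We claim that every finite subcomplex $C\subseteq Y_D$ can be homotoped into it.

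Choose $a,b\in D$ at maximal distance, and put
$$(\theta f)(z_1,\dots,z_n)=f(z_1,\dots,z_{n-1},a)\,\frac{z_n-b}{a-b}.$$
The last factor maps $D$ into $\mathcal O_v$. So $\theta$ preserves all the subgroups that define $Y_D$, and it induces a self-map of $Y_D$.

The polynomial $f-\theta f$ is divisible by $z_n-a$. Over any given polydisc in the first $n-1$ variables, it therefore takes values in $L$ once $z_n$ is close enough to $a$. As $C$ has finitely many cells, we get $r_{D'}=r_{D'}\theta$ on $C$ for a sufficiently small disc $D'\ni a$.

Likewise, $\theta f$ is divisible by $z_n-b$. So $r_{D''}\theta$ maps $C$ into $T_v^n$ for a sufficiently small disc $D''\ni b$. The claim follows from the chain of maps $C\to Y$
$$\text{inclusion}\simeq r_{D'}=r_{D'}\theta\simeq\theta\simeq r_{D''}\theta .$$

For $n=1$ the claim shows that $Y$ is connected. For $n\ge2$, the theorems of van Kampen and Mayer–Vietoris show that $\pi_1(Y)$, and $H_i(Y)$ for $1\le i\le n-1$, are generated by classes from the fibres $Y_D$. These classes vanish by the claim, and the Hurewicz theorem finishes the proof. ∎

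Now let $P=P_m(R)$. The group $\mathrm{Aff}(R)^m$ acts on it by $(gf)(z)=f(g^{-1}z)$. The constants form a trivial submodule $R\subseteq P$.

**Proposition 2.2.** *The $\mathrm{Aff}(R)^m$-module $P$ is regular.*

*Proof.* We use the Riemann–Roch theorem for the projective line. For integers $n_v$, the intersection $R\cap\prod_{v\in S}\pi_v^{-n_v}\mathcal O_v$ is finite, and
$$R+\prod_{v\in S}\pi_v^{-n_v}\mathcal O_v=\prod_{v\in S}K_v\qquad\text{if }\sum_v n_v\ge0. \tag{1}$$

*The base.* Let $X\subseteq\prod_{v\in S}T_v$ be the horosphere $\sum_v h_v=0$. Its cells are its intersections with the cubes of the product. The divisor map sends $R^\times$ onto the integer vectors of sum zero and has finite kernel. Together with the facts just quoted, this shows that $\mathrm{Aff}(R)$ acts cocompactly on $X$ with finite stabilizers. Our base will be $X^m$.

*The subspaces.* A point $x\in X^m$ has components $x_v=(x_{v,1},\dots,x_{v,m})\in T_v^m$. Define $P_m(K_v)_{x_v}$ using $L_v=\pi_v^{-m}\mathcal O_v$, and put
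$$P_x=P\cap\prod_v P_m(K_v)_{x_v}.$$
This family is equivariant.

Write $n_{v,i}=\lceil h_v(x_{v,i})\rceil$, so that $0\le\sum_v n_{v,i}\le q$. By (1), there are $a_i\in R$ with $a_i\in D(x_{v,i})$ for all $v$. Expand a polynomial as
$$f=\sum_{I\subseteq\{1,\dots,m\}}c_I\prod_{i\in I}(z_i-a_i).$$
Taking finite differences shows that $f\in P_m(K_v)_{x_v}$ if and only if
$$c_I\in\pi_v^{-m+\sum_{i\in I}n_{v,i}}\,\mathcal O_v\qquad\text{for all }I.$$
Hence $P_x$ is finite. Since $\sum_v(m-\sum_{i\in I}n_{v,i})\ge0$, we may apply (1) to each coefficient and obtain
$$P/P_x\cong\prod_v P_m(K_v)/P_m(K_v)_{x_v}. \tag{2}$$

*Connectivity.* Let $F$ be finite-dimensional. The locally finite complexes $Y_v=Y_m(K_v\otimes F,L_v\otimes F)$ are $(m-1)$-connected by Lemma 2.1. Let $\beta_v\colon Y_v\to\mathbb R^m$ record the $m$ heights. By (2),
$$X^m\langle P\otimes F\rangle=Y:=\Bigl\{y\in\prod_vY_v:\sum_v\beta_v(y_v)=0\Bigr\}.$$

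The discs containing a given point of $K_v$ form a line in $T_v$. A product of $m$ such lines, together with a fixed polynomial, defines a subcomplex of $Y_v$, which we call a *sheet*. The sheets cover $Y_v$, and $\beta_v$ maps each of them homeomorphically onto $\mathbb R^m$.

Let $\Theta$ be the join, over $v\in S$, of the discrete sets of sheets of $Y_v$. A simplex $s$ of $\Theta$ selects one sheet for each $v$ in a non-empty set $I\subseteq S$. Let $Y(s)\subseteq Y$ be the subcomplex on which $y_v$ lies in the selected sheet for all $v\in I$. Solving the equation $\sum\beta_v=0$ for one of these coordinates gives
$$Y(s)\cong\mathbb R^{m(|I|-1)}\times\prod_{v\notin I}Y_v .$$
So $Y(s)$ is $(m-1)$-connected.

Consider $Z=\bigcup_sY(s)\times s\subseteq Y\times\Theta$. The fibres of $Z\to\Theta$ are the spaces $Y(s)$. The fibres of $Z\to Y$, and $\Theta$ itself, are joins of $q$ non-empty sets. They are therefore $(q-2)$-connected, and $q-2\ge m-1$. Two applications of Lemma 1.2 show that $Y$ is $(m-1)$-connected. ∎

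In particular, $P\rtimes\mathrm{Aff}(R)^m$ is a group of type $F_m$ whose centre contains $R$.

## 3 Groups from coefficient systems

Let $A=R\otimes R$. This is a Noetherian domain with fraction field $k(x,y)$. Let $\Delta$ be a finite simplicial complex, and regard its simplices as non-empty sets of vertices. To each vertex $i$ we assign

- a copy $A_i$ of $A$;
- a *block* of $2m$ variables, $m$ for each tensor factor of $A_i$;
- the group $\Lambda_i=\mathrm{Aff}(R)^{2m}$ of affine substitutions in these variables, one factor for each variable.

Put $\Lambda=\prod_i\Lambda_i$ and $A_J=\bigotimes_{i\in J}A_i$. For an $A_J$-module $M$, define
$$M[z_J]=M\otimes_{A_J}P^{\otimes2|J|}.$$
Its elements are the polynomials with coefficients in $M$ that have degree at most one in each variable of the blocks in $J$. The group $\Lambda$ acts by substitution, and the factors outside $J$ act trivially. The functor $M\mapsto M[z_J]$ is exact.

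Let $\mu_J$ be the product of all variables in the blocks of $J$. If elements $u$ generate $M$ over $A_J$, then the elements $u\mu_J$ generate $M[z_J]$ over $\mathbb Z\Lambda$. Indeed, scalings produce $M\mu_J$, and differences of translates remove variables.

**Lemma 3.1.** *Let $C$ be a finite direct sum of modules $M[z_J]$, where each $M$ is finitely generated over the corresponding $A_J$. Then $C\rtimes\Lambda$ is of type $F_m$.*

*Proof.* Let $U$ be the tensor product of copies of $P\oplus k$, two for each vertex. It is a regular $\Lambda$-module by Proposition 2.2, Observation 1.4 and Lemma 1.5. Each $A_J[z_J]$ is a direct summand of $U$.

Resolve each $M$ by finitely generated free $A_J$-modules. This gives a resolution of $C$ by direct summands of modules $U^c$. Observation 1.4 and Lemma 1.6 now produce a classifying space for $C\rtimes\Lambda$ with finite $m$-skeleton. ∎

A *coefficient system* $\mathcal V$ on $\Delta$ consists of an $A_J$-module $V_J$ for each simplex $J$, and of $A_{J'}$-linear maps $V_J\to V_{J'}$ for the faces $J'\subseteq J$, compatible with composition. We require $V_J$ to be free of finite rank over $A_i$ for each $i\in J$. The homology $H_*(\Delta;\mathcal V)$ is that of the complex with terms $\bigoplus_{\dim J=n}V_J$ and the usual alternating boundary map. In general this complex is only $k$-linear.

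**Theorem 3.2.** *To $(\Delta,\mathcal V)$ one can associate a central extension*
$$1\to H_0(\Delta;\mathcal V)\to\widetilde G\to G\to1$$
*with the following properties.*

1. *$\widetilde G$ is finitely presented and soluble of derived length at most $3$.*
2. *If $H_n(\Delta;\mathcal V)=0$ for all $n\ge1$, then $\widetilde G$ is of type $F_m$.*
3. *Let $0\le j\le m-2$. If $H_n(\Delta;\mathcal V)$ vanishes for $n<j$ and is infinite for $n=j$, then $G$ is of type $F_{j+1}$ but not of type $FP_{j+2}$.*
4. *$G$ is linear over $k(x,y)$. Generating matrices can be computed from explicit bases and structure maps of $\mathcal V$.*

*Proof.* Define a chain complex of $\Lambda$-modules by
$$C_n=\bigoplus_{J_0\supsetneq\dots\supsetneq J_n}V_{J_0}[z_{J_n}].$$
The boundary is the alternating sum of the maps that omit one $J_l$. Omitting $J_0$ applies $V_{J_0}\to V_{J_1}$ to the coefficients. Omitting $J_n$ is the inclusion $V_{J_0}[z_{J_n}]\subseteq V_{J_0}[z_{J_{n-1}}]$. The other omissions are identity maps. All these maps are equivariant.

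As a complex of vector spaces, $C$ is the direct sum of subcomplexes $C^\mu$, one for each monomial $\mu$.

- The complex $C^1$ of constants computes $H_*(\Delta;\mathcal V)$ on the barycentric subdivision. The group $\Lambda$ acts trivially on it.
- Suppose $\mu\ne1$, and let $J(\mu)$ be the set of blocks occurring in $\mu$. Then $C^\mu$ is formed from the chains of simplices containing $J(\mu)$. It is zero unless $J(\mu)$ is a simplex. In that case, appending the least element $J(\mu)$ to chains contracts $C^\mu$ onto $V_{J(\mu)}$ in degree zero.

Thus $H_n(C)=H_n(\Delta;\mathcal V)$ for $n\ge1$, with trivial action, and as a vector space
$$W:=H_0(C)=Z\oplus\bigoplus_{\mu\neq1}V_{J(\mu)}\,\mu,\qquad Z=H_0(\Delta;\mathcal V). \tag{3}$$
Here $Z$ is a trivial submodule. Put $\widetilde G=W\rtimes\Lambda$ and $G=\widetilde G/Z$.

Each $V_{J_0}$ is finitely generated over $A_{J_n}$. By Lemmas 3.1 and 1.6, there is a complex $Y$ with finite $m$-skeleton such that $\pi_1(Y)=\widetilde G$ and $\pi_{n+1}(Y)=H_n(\Delta;\mathcal V)$ for $n\ge1$. Since $\Lambda$ is metabelian, this proves assertions 1 and 2.

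For assertion 3, first let $j=0$. The exact sequence $H_2(G)\to Z\to H_1(\widetilde G)$ shows that $H_2(G)$ is not finitely generated, because $Z$ is infinite of exponent $p$. So $G$ is not of type $FP_2$.

Now let $j\ge1$. Then $G=\widetilde G$, and the universal cover $\widetilde Y$ is $j$-connected. Hence $G$ is of type $F_{j+1}$. If $G$ were of type $FP_{j+2}$, the cellular $(j+1)$-cycles of $\widetilde Y$ would form a finitely generated $\mathbb ZG$-module, by Schanuel's lemma. So would their quotient $H_{j+1}(\widetilde Y)=H_j(\Delta;\mathcal V)$. This is impossible for an infinite trivial module of exponent $p$.

For assertion 4, fix a vertex $i$. The monomials that do not involve the block of $i$ span a $\Lambda$-subcomplex of $C$. In the quotient, only chains with $i\in J_n$ survive. So the quotient is a complex of $A_i$-modules on which $\Lambda$ acts $A_i$-linearly. Its zeroth homology is
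$$W_i=\bigoplus_{J(\mu)\ni i}V_{J(\mu)}\,\mu ,$$
which is free of finite rank over $A_i\cong A$.

By (3), the map $W\to\bigoplus_iW_i$ has kernel $Z$. The affine action of $G$ on $\bigoplus_iW_i$, together with a faithful representation of $\Lambda$ over $R\subset A$, embeds $G$ in some $\mathrm{GL}_n(A)$. We gave explicit generators of $\Lambda$ and of the summands of $C_0$ above, and their matrices can be read off from this description. ∎

## 4 Machines

This section collects standard constructions in the form we need.

A *register machine* has a finite set $Q$ of states and finitely many registers holding non-negative integers. Each state carries one instruction of one of three kinds:

- halt;
- increase a given register by one, and go to a given state;
- decrease a given register by one if it is positive, and go to one of two given states according to whether this was possible.

A *configuration* consists of a state and arbitrary register contents. A machine is *aperiodic* if no configuration recurs in any run.

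Let $\varphi$ be a partial recursive function. Consider the following program, with initial state $\sigma_0$:

> Repeat $y:=y+1$ until the computation of $\varphi(e)$ ends within $y$ steps with a value at most $y$.

The test is primitive recursive. So it can be evaluated by nested bounded loops [18] that initialize their own scratch registers and leave $e$ and $y$ unchanged. Give each loop a private counter that is only decreased while the loop runs. By induction on the nesting depth, a pass through the program then terminates from every configuration, including meaningless ones. All later passes work correctly for the values of $e$ and $y$ that they find. In particular, if $\varphi$ is total, the machine halts from every configuration.

We encode the registers by prime exponents, following Minsky [19] and Conway [12]. Assign distinct primes to the registers, using $p$ for the register $e$. Choose one further prime $p_0$, and let $M$ be the product of all these primes. A pair $(\sigma,n)$ with $n\ge1$ represents the state $\sigma$ with register contents given by the exponents in $n$. One step of the machine, followed by multiplication by $p_0$, has the form
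$$(\sigma,n)\longmapsto(\sigma',\lambda n). \tag{4}$$
Here $\sigma'$ and $\lambda\in\mathbb Q_{>0}$ depend only on $\sigma$ and on $n \bmod M$, and both $\lambda n$ and $\lambda M$ are integers.

**Observation 4.1.** A step (4) raises the exponent of $p_0$ by one and preserves the part of $n$ prime to $M$. For $c$ prime to $M$, the run from $(\sigma_0,p^ec)$ halts if and only if $\varphi(e)$ is defined, and it then ends with $n\ge\varphi(e)$. If $\varphi$ is total, every run halts.

**Lemma 4.2.** *From a program for $\varphi$ one can compute an aperiodic machine $\mathcal M_\varphi$ with two registers such that the following hold.*

1. *The run from $(\sigma_0,p^e,0)$ halts if and only if $\varphi(e)$ is defined. In that case some register reaches a value at least $\varphi(e)$.*
2. *All runs halt if and only if $\varphi$ is total.*
3. *Every step changes the state.*

*Proof.* Simulate (4) on configurations $(\sigma,n,0)$ as follows. Halt if $n=0$ or if $\sigma$ is a halting state. Otherwise, empty the first register, adding $\lfloor n/M\rfloor$ to the second and keeping the remainder $b$ in the state. Then empty the second register, adding $\lambda M$ to the first for each unit removed. Finally add $\lambda b$ and go to $\sigma'$.

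Each phase terminates from any configuration. So every run either halts or reaches some $(\sigma,n,0)$, after which it follows (4). Observation 4.1 gives aperiodicity and the first two assertions. For the third, add to the state a bit that flips at every step. ∎

## 5 The Frobenius map as a stack

We regard $S$ as an alphabet. For $c\in k^\times$ put
$$b_c=(t-c)^{q-1},\quad \epsilon_c=(t-c)^{-1},\qquad\text{and put}\qquad b_\infty=\epsilon_\infty=1.$$
A letter $s\in S$ acts $k$-linearly on $R$ by $s*f=b_sf^q$. Note that $s*\epsilon_s=\epsilon_s$. Hence every eventually constant sequence $\omega=s_1\dots s_nsss\dots$ determines an element
$$\epsilon_\omega=s_1*(\cdots*(s_n*\epsilon_s)),$$
and $s*\epsilon_\omega=\epsilon_{s\omega}$. This is a variant of the digit decomposition used in the theory of automatic sequences [11].

**Lemma 5.1.** *Let $R_n\subset R$ consist of the functions with poles of order at most $q^n$ at the finite places of $S$, and of order less than $q^n$ at $\infty$. The elements $\epsilon_\omega$ with $\omega$ constant from position $n+1$ on form a basis of $R_n$. Consequently, all the $\epsilon_\omega$ form a basis of $R$.*

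*Proof.* As functions on $k$, the $b_s$ are the constant $1$ and the functions $1-\mathbf 1_{\{c\}}$ for $c\ne0$. They are linearly independent, so they form a basis of the polynomials of degree less than $q$. We have
$$R_n=\bigl\{f/(t^{q-1}-1)^{q^n}:f\in k[t],\ \deg f<q^{n+1}\bigr\}.$$
Every polynomial of degree less than $q^{n+2}$ is uniquely of the form $\sum_sb_sf_s^q$ with $\deg f_s<q^{n+1}$. Thus $R_{n+1}=\bigoplus_s s*R_n$. The $\epsilon_s$ form a basis of $R_0$, and the claim follows by induction. ∎

The proof also shows that the $b_s$ form a basis of $R$ over its subring of $q$-th powers.

Let $Q$ be the state set of $\mathcal M_\varphi$. Put $V=A^Q$, with standard generators $1_\sigma$. By Lemma 5.1, the elements
$$[\sigma,\omega_1,\omega_2]=(\epsilon_{\omega_1}\otimes\epsilon_{\omega_2})\,1_\sigma$$
form a $k$-basis of $V$.

Fix two distinct letters $a,b$. An eventually constant sequence is uniquely of the form $(ab)^n\omega'$, where the *tail* $\omega'$ does not begin with $ab$. We read $n$ as the content of a register. A basis element of $V$ is thus a configuration together with a pair of tails. Let $N\colon V\to V$ be the linear map that performs one step and keeps the tails. It sends basis elements with a halting state to zero.

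The map $N$ is given by finitely many *rules*. A rule has the form
$$[\sigma,u_1\omega_1,u_2\omega_2]\longmapsto[\sigma',u_1'\omega_1,u_2'\omega_2]\qquad\text{or}\qquad[\sigma,\omega_1,\omega_2]\longmapsto0 ,$$
where $\omega_1,\omega_2$ are arbitrary and the $u_i,u_i'$ are fixed words of length at most two. Indeed, an increase prefixes $ab$, a decrease removes $ab$, and a register is empty exactly when its first two letters are not $ab$. Every basis element is the left side of exactly one instance of one rule.

For a rule $\rho$, let $\partial_\rho\colon A\to V$ send $\epsilon_{\omega_1}\otimes\epsilon_{\omega_2}$ to the left side minus the right side. Define the *$\rho$-action* of $A$ on $V$ as follows. The element $f_1\otimes f_2$ multiplies

- the coordinate $\sigma$ by $f_1^{q^{|u_1|}}\otimes f_2^{q^{|u_2|}}$;
- the coordinate $\sigma'$ by $f_1^{q^{|u_1'|}}\otimes f_2^{q^{|u_2'|}}$;
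- every other coordinate by $f_1\otimes f_2$.

This is unambiguous because $\sigma\ne\sigma'$. For a halting rule, use the standard action. In each case $\partial_\rho$ is $A$-linear for the $\rho$-action. All these actions commute, and each makes $V$ a free module with an explicit finite basis.

**Lemma 5.2.** *The map $\partial=\sum_\rho\partial_\rho\colon\bigoplus_\rho A\to V$ is injective. A basis element lies in its image if and only if its run halts. The cokernel is zero if $\varphi$ is total, and infinite otherwise.*

*Proof.* Taking left sides identifies $\bigoplus_\rho A$ with $V$, and $\partial$ with $1-N$. If $u=Nu\ne0$, then every element of the finite support of $u$ has a predecessor in that support. This contradicts aperiodicity.

If the run from $c$ halts, then $c=(1-N)\sum_{l\ge0}N^lc$, and the sum is finite. For the converse, fix a pair of tails. Consider the linear form that is $1$ on the basis elements with these tails whose runs do not halt, and $0$ on all other basis elements. It vanishes on the image of $1-N$. This proves the second assertion. There are infinitely many pairs of tails, so the third follows from Lemma 4.2. ∎

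**Lemma 5.3.** *For each $j\ge0$ one can compute a pair $(\Delta,\mathcal V)$ with $H_j(\Delta;\mathcal V)=\operatorname{coker}\partial$ and with no other non-zero homology.*

*Proof.* Start with a simplex $J=\{o_0,\dots,o_j\}$. For every rule $\rho$, introduce new vertices $\rho_0,\dots,\rho_{j+1}$, and put
$$J_{\rho,l}=\{\rho_0,\dots,\rho_{l-1},o_l,\dots,o_j\}\qquad(0\le l\le j+1).$$
Thus $J_{\rho,0}=J$. The maximal simplices of $\Delta$ are the sets $J_{\rho,l}\cup\{\rho_l\}$. Assign coefficients as follows.

- The simplices $J_{\rho,l}$, and the simplices $J_{\rho,l}\cup\{\rho_l\}$ with $l\le j$, receive $V$. The maps between them are identities. The rings of the vertices $o_i$ act in the standard way, and those of the vertices $\rho_i$ act by the $\rho$-action.
- The simplex $\{\rho_0,\dots,\rho_{j+1}\}$ receives $A$, with all its vertex rings acting by multiplication. Its map to the face $J_{\rho,j+1}$ is $\partial_\rho$.
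- All other simplices receive zero.

These maps have the required linearity. Compatibility with composition is automatic, since only two consecutive dimensions carry non-zero coefficients. After cancelling the identity maps, the chain complex reduces to $\partial$, up to signs on the summands, in degrees $j+1$ and $j$. Now use the injectivity of $\partial$. ∎

**Proof of Theorem A(2).** Apply Lemma 5.3 in degree $j-2$, and compute the matrix group $G$ of Theorem 3.2. If $\varphi$ is total, all homology vanishes, so $G=\widetilde G$ is of type $F_m$. Otherwise $G$ is of type $F_{j-1}$ but not of type $FP_j$. Totality of $\varphi$ is undecidable. ∎

**Proof of Theorem B.** Choose $\varphi$ with non-recursive domain, and apply Lemma 5.3 in degree zero. By Theorem 3.2, the group $\widetilde G$ is of type $F_m$ and contains $\operatorname{coker}\partial$. Consider
$$c_e=[\sigma_0,\ (ab)^{p^e}aaa\dots,\ aaa\dots]=(f_e\otimes\epsilon_a)\,1_{\sigma_0},$$
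where $f_e\in R$ is computable from $e$.

In the block of $o_0$, choose variables $z$ and $z'$ belonging to the first and second tensor factor. Let $\tau_e$ substitute $z+f_e$ for $z$, and let $\tau'$ substitute $z'+\epsilon_a$ for $z'$. In $V[z_{\{o_0\}}]$ we have
$$c_e=(\tau_e-1)(\tau'-1)(zz'\,1_{\sigma_0}). \tag{5}$$
So the class of $c_e$ is represented by a double commutator $w_e$, which is computable as a word in the generators of $\widetilde G$. By Lemmas 5.2 and 4.2, we have $w_e=1$ if and only if $\varphi(e)$ is defined.

The word problem is therefore unsolvable. In particular $\widetilde G$ is not metabelian, so its derived length is $3$. ∎

## 6 Dehn functions

When $\varphi$ is total, the central subgroup $\operatorname{coker}\partial$ vanishes and $\widetilde G$ is linear. All the words $w_e$ are then trivial. We show that their areas still reflect the size of the computation.

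**Proof of Theorem C.** We may assume that $g$ is non-decreasing. The elements $f_e\in R$ do not depend on the machine. Choose a strictly increasing positive recursive function $\ell$ such that the translation by $f_e$ has word length at most $\ell(e)$ in $\mathrm{Aff}(R)$. Put
$$r_e=e\,\ell(e),\qquad \varphi(e)=e\,g(r_{e+1})+r_e+4 .$$
Apply Lemma 5.3 in degree zero to $\mathcal M_\varphi$. Since $\varphi$ is total, the group $G=\widetilde G$ is soluble, linear and of type $F_m$.

*A presentation.* The complex $\Delta$ consists of the paths $o_0,\rho_0,\rho_1$, and the end vertices $\rho_1$ have coefficient zero. Define $\mathcal V^+$ by giving each $\rho_1$ the coefficient $A$ instead, with the identity map from the adjacent edge. Then $H_0(\Delta;\mathcal V^+)=V$. Theorem 3.2 provides a finitely presented group $G^+=W^+\rtimes\Lambda$, where $W^+$ is the module (3) for $\mathcal V^+$.

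The complex $C$ for $\mathcal V$ is the quotient of the one for $\mathcal V^+$ by the module
$$U=\bigoplus_\rho A[z_{\{\rho_1\}}],$$
placed in degree zero. The map $U\to W^+$ is injective. On non-constant monomials this follows from (3), and on constants the map is $\partial$. Thus $G=G^+/U$. We present $G$ by a finite presentation of $G^+$ together with one relator for each generator $\mu_{\{\rho_1\}}$ of $U$.

*The lower bound.* Say that an element of $A$ has *height* at most $h$ if it is a sum of tensors $f_1\otimes f_2$ in which all poles have order at most $h$. The height of an element of $U$ is the largest height of its coefficients. Each generator of $G^+$ raises heights in $U$ by at most a constant. In what follows, the constants $\kappa_i$ do not depend on $e$.

By (5), the word $w_e$ represents $c_e$ in $G^+$ and has length at most $\kappa_1\ell(e)$. Let $\alpha_e$ be its area in $G$. A van Kampen diagram expresses $w_e$ as a product of $\alpha_e$ conjugates of relators and their inverses, with conjugators of length at most $\kappa_2(\alpha_e+\ell(e))$. Evaluating this product in $G^+$ shows that $c_e$, as an element of $U$, has height at most $\kappa_3(\alpha_e+\ell(e))$.

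On the other hand, we know this element of $U$ exactly: it is $\partial^{-1}c_e$. This is a sum of distinct basis vectors $\epsilon_{\omega_1}\otimes\epsilon_{\omega_2}$ of $\bigoplus_\rho A$, one for each instance of a rule used in the run from $c_e$.

During the run, a register reaches a value $n\ge\varphi(e)\ge4$. So one of the sequences $\omega_i$ that occur begins with $(ab)^{n-1}$, and is not constant from position $n+1$ on. By Lemma 5.1, the corresponding component of $\partial^{-1}c_e$ lies outside $R_n\otimes R_n$. Its height is therefore at least $q^n$. Hence
$$\kappa_3(\alpha_e+\ell(e))\ge\varphi(e).$$

*Conclusion.* Let $\delta$ be the Dehn function of any finite presentation of $G$. By the usual comparison of presentations, there is a constant $\kappa$ with
$$\kappa\,\delta(\kappa\,\ell(e))+\kappa\,\ell(e)\ge\varphi(e)\qquad\text{for all }e.$$
For $e\ge\kappa$ this gives $e\,\delta(r_e)+r_e\ge\varphi(e)$, so $\delta(r_e)\ge g(r_{e+1})$. Thus $\delta(r)\ge g(r)$ whenever $r_e\le r\le r_{e+1}$ and $e\ge\kappa$. ∎

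## 7 Subgroups of arithmetic Borel groups

A global function field provides only one of the stacks of Section 5. We therefore work directly with (4), writing $n$ as an exponent of $t$. The obstruction to finite presentability will now be the kernel of the boundary map.

Fix a function $\varphi$ with non-recursive domain, and let $Q$ be the state set of the system (4). Choose a prime $l$ that does not divide $(q-1)M$. Let $r$ be a common multiple of $(q-1)Ml$ and of all the numbers $(q-1)\lambda M$. Put
$$R'=k[t,(t^r-1)^{-1}]\subset k[[t]].$$
This is the ring of $S'$-integers of $k(t)$ for a finite set $S'$.

For each pair $\rho=(\sigma,b)$ with $\sigma\in Q$ and $1\le b\le M$, define $\partial_\rho\colon R\to R'^{\,Q}$ by
$$\partial_\rho f=t^bf(t^M)\,1_\sigma-t^{\lambda b}f(t^{\lambda M})\,1_{\sigma'} .$$
Here $\sigma'$ and $\lambda$ are given by (4) for $n\equiv b \pmod M$. If $\sigma$ is a halting state, the second term is omitted. For an input $e$, add one more index $\rho=*$, with
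$$\partial_*f=t^{p^e}f(t^{p^eMl})\,1_{\sigma_0}.$$
All the substitutions used map $R$ into $R'$. For $\partial_*$ this holds for every $e$, because the characteristic is $p$. Let $D_e$ be the kernel of $\sum_\rho\partial_\rho\colon\bigoplus_\rho R\to R'^{\,Q}$.

**Lemma 7.1.** *The space $D_e$ is infinite if $\varphi(e)$ is defined, and zero otherwise.*

*Proof.* Identify $(\sigma,n)$ with $t^n1_\sigma$. Let $N$ be the step operator (4), set to zero on halting states. It acts on formal power series, since every pair has finitely many predecessors. For a tuple $(f_\rho)$ put
$$u=\sum_{\sigma,b}t^bf_{\sigma,b}(t^M)\,1_\sigma,\qquad s=\partial_*f_* .$$
The pair $(u,s)$ determines the tuple, and the tuple lies in $D_e$ exactly when $(1-N)u+s=0$. Since $N$ raises the exponent of $p_0$, this equation is equivalent to
$$u=-\sum_{j\ge0}N^js, \tag{6}$$
where each coefficient on the right is a finite sum.

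The series $s$ is supported on the pairs $(\sigma_0,p^e(1+Mli))$ with $i\ge0$. By Observation 4.1, their runs are pairwise disjoint and contain no repetitions. They are all finite if $\varphi(e)$ is defined, and all infinite otherwise.

Suppose $\varphi(e)$ is defined. Then each choice $f_*=t^i$ gives a polynomial solution of (6). So $D_e$ is infinite.

Suppose $\varphi(e)$ is undefined, and consider an element of $D_e$. By (6), only exponents prime to $l$ occur in $u$. So the coefficient sequence of each $f_{\sigma,b}$ vanishes on a residue class modulo $l$.

This sequence is also eventually periodic, with a period of the form $(q-1)q^n$, because $f_{\sigma,b}$ can be written with denominator $t^{(q-1)q^n}-1$. That period is prime to $l$, so the sequence is eventually zero. Hence $u$ has finite support. Since the runs are disjoint and infinite, (6) forces $s=0$, and then $u=0$. ∎

**Proof of Theorem A(1).** Let
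$$\Gamma=\prod_\rho\bigl(P\rtimes\mathrm{Aff}(R)^m\bigr).$$
This group is of type $F_m$ by Proposition 2.2, and the constants $\bigoplus_\rho R$ are central in it. Put $\Gamma_e=\Gamma/D_e$. If $\varphi(e)$ is undefined, then $\Gamma_e=\Gamma$ is of type $F_m$. If $\varphi(e)$ is defined, the exact sequence $H_2(\Gamma_e)\to D_e\to H_1(\Gamma)$ shows that $\Gamma_e$ is not of type $FP_2$.

It remains to embed all the $\Gamma_e$ effectively in one Borel group. Each $\partial_\rho$ has one or two terms of the form $\pm t^\beta f(t^\nu)1_\sigma$. For each term, take a copy of $P_m(R')$. Let the $\rho$-th factor $\mathrm{Aff}(R)^m$ act on this copy through the substitution $t\mapsto t^\nu$, and let the other factors act trivially.

Form the direct sum of $R'^{\,Q}$ and all these copies. In each copy, identify the constant polynomial $1$ with the corresponding vector $\pm t^\beta1_\sigma$. The result is a free $R'$-module $E$. It has a basis consisting of the $1_\sigma$ followed by the non-constant monomials in order of increasing degree. The group $\prod_\rho\mathrm{Aff}(R)^m$ acts faithfully on $E$ by upper triangular matrices.

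Map the $\rho$-th copy of $P$ to $E$ by substituting $t\mapsto t^\nu$ in the coefficients and summing over the terms of $\partial_\rho$. The resulting map $\bigoplus_\rho P\to E$ is equivariant. An element of its kernel has no non-constant monomials, and on constants the map equals $\sum_\rho\partial_\rho$. So its kernel is $D_e$.

The affine action on $E$ therefore embeds $\Gamma_e$ in a group of upper triangular matrices over $R'$. Appending the inverse of the determinant as one more diagonal entry places it in $\mathcal B(R')\le\mathrm{SL}_n(R')$. Neither $n$ nor $R'$ depends on $e$, and generators of $\Gamma_e$ are computable from $e$. Since the domain of $\varphi$ is not recursive, this proves the theorem for $k(t)$.

A general $K$ containing $k$ is a finite extension of a field $k(t)$. In that case we replace $S'$ by the set of places of $K$ above it. ∎

## References

[1] H Abels, *An example of a finitely presented solvable group*, in: Homological Group Theory, Cambridge University Press (1979) 205–211

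[2] H Abels, *Finite presentability of $S$-arithmetic groups. Compact presentability of solvable groups*, Springer LNM 1261 (1987)

[3] H Abels, K S Brown, *Finiteness properties of solvable $S$-arithmetic groups: an example*, J. Pure Appl. Algebra 44 (1987) 77–83

[4] H Åberg, *Bieri–Strebel valuations (of finite rank)*, Proc. London Math. Soc. 52 (1986) 269–304

[5] M Bestvina, N Brady, *Morse theory and finiteness properties of groups*, Invent. Math. 129 (1997) 445–470

[6] R Bieri, J R J Groves, *Metabelian groups of type $(FP)_\infty$ are virtually of type $(FP)$*, Proc. London Math. Soc. 45 (1982) 365–384

[7] R Bieri, R Strebel, *Valuations and finitely presented metabelian groups*, Proc. London Math. Soc. 41 (1980) 439–464

[8] K S Brown, *Finiteness properties of groups*, J. Pure Appl. Algebra 44 (1987) 45–75

[9] K-U Bux, *Finiteness properties of certain metabelian arithmetic groups in the function field case*, Proc. London Math. Soc. 75 (1997) 308–322

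[10] K-U Bux, *Finiteness properties of soluble arithmetic groups over global function fields*, Geom. Topol. 8 (2004) 611–644

[11] G Christol, *Ensembles presque périodiques $k$-reconnaissables*, Theoret. Comput. Sci. 9 (1979) 141–145

[12] J H Conway, *Unpredictable iterations*, in: Proceedings of the 1972 Number Theory Conference, Boulder (1972) 49–52

[13] P G Goerss, J F Jardine, *Simplicial homotopy theory*, Birkhäuser (1999)

[14] O Kharlampovich, *A finitely presented solvable group with unsolvable word problem*, Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981) 852–873

[15] O Kharlampovich, A Myasnikov, M Sapir, *Algorithmically complex residually finite groups*, Bull. Math. Sci. 7 (2017) 309–352

[16] D H Kochloukova, *The $FP_m$-conjecture for a class of metabelian groups*, J. Algebra 184 (1996) 1175–1204

[17] P H Kropholler, *On groups of type $(FP)_\infty$*, J. Pure Appl. Algebra 90 (1993) 55–67

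[18] A R Meyer, D M Ritchie, *The complexity of loop programs*, Proc. 22nd ACM National Conference (1967) 465–469

[19] M Minsky, *Computation: finite and infinite machines*, Prentice-Hall (1967)

[20] D Quillen, *Homotopy properties of the poset of nontrivial $p$-subgroups of a group*, Adv. Math. 28 (1978) 101–128

[21] Y Santos Rego, *On the finiteness length of some soluble linear groups*, arXiv:1901.06704

[22] G Segal, *Categories and cohomology theories*, Topology 13 (1974) 293–312

[23] S Witzel, *Abels's groups revisited*, arXiv:1206.0977
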